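# Algebraic decay of the defect density in the planar $Q$-tensor flow of liquid crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional $Q$-tensor flow with thermal noise of small amplitude $\sigma$ coarsens. For every initial state and every large periodic box, the expected number of defects per unit area, averaged over $[0,T]$, is at most $C[(T^{-1}+\sigma^2)\log^8(e/\sigma)]^{1/18}$, where $C$ is absolute. The core size is fixed and the defects need not be dilute. The main step is a quantitative instability theorem: a nearly stationary state with two defects at distance $d$ has a localized unstable direction with rate at least $cd^{-4}/\log d$. No condition at infinity is required, and the proof is not computer-assisted.

## 1. Introduction

A nematic film that is cooled quickly from the isotropic phase fills with point defects. The defects then move and annihilate, and the ordered regions grow. In the Landau–de Gennes theory [7], a planar nematic is described by a symmetric traceless $2\times2$ tensor $Q$ with free energy
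$$\int \frac{L_1}{2}|\nabla Q|^2+\frac{L_2+L_3}{2}|\operatorname{div}Q|^2+\frac a2\operatorname{tr}(Q^2)+\frac c4\operatorname{tr}^2(Q^2)\,dx,\qquad a<0<c .$$
Under periodic boundary conditions its gradient flow is
$$\partial_tQ=L\Delta Q-aQ-c\operatorname{tr}(Q^2)Q,\qquad L=L_1+\tfrac12(L_2+L_3)>0. \tag{1.1}$$
The defects are the zeros of $Q$. Equation (1.1) is also the Ginzburg–Landau heat flow, that is, the soft-spin XY model.

Cai, Shen and Xu [4] analysed a first-order scheme for a planar $Q$-tensor flow. Hou, Li, Qiao and Zheng [9] constructed linear schemes that dissipate a modified energy and preserve the maximum bound. In their simulations the defects disappear and the director becomes uniform. Energy dissipation and the maximum bound do not explain this, since both would still hold if the flow froze into a stable array of defects. Scaling arguments and simulations predict a defect density of order $t^{-1}$, up to a logarithm [3, 19].

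Lin [14], Jerrard and Soner [10], and Bethuel, Orlandi and Smets [2] described the motion of a bounded number of defects as the core size tends to zero. These results do not cover a positive density of defects at fixed core size. The method of Kohn and Otto [13] limits how fast a system can coarsen, but does not show that it coarsens.

On the static side, stable defects were excluded in convex domains with Neumann conditions [11], and in several settings with small cores [6, 18]. Recently Liu and Zhao [15] classified the stable entire solutions whose modulus tends to one at infinity, with the help of interval arithmetic. Their hypothesis excludes the infinite arrays that could stop coarsening, and their theorem does not treat nearly stationary states.

This paper has two goals:

- to prove that every nearly stationary state with two defects is unstable, at a rate polynomial in their distance (Theorem 3.4);
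- to deduce that, with small noise, the defect density decays algebraically, uniformly in the initial state and the volume, with only logarithmic dependence on the noise (Theorem 4.2).

We know of no earlier proof that the defect density of this model becomes small, even without a rate. The exponent obtained is far from the predicted one. Some noise is necessary in a statement about all initial states, because $Q\equiv0$ is stationary.

Theorem 3.4 is an analogue of Earnshaw's theorem that point charges have no stable equilibrium. As in [15], we test the second variation with modified translation modes of the radial defect. The fields in [15] are compositions with the inverse of that defect, whereas ours are affine in the solution and centred at one of its zeros. Division by the radial profile and the associated Pohozaev identity come from Mironescu [16]. The coupling in Section 4 adapts an idea of Jin et al. [12].

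Section 2 contains the model and estimates for the radial defect. Section 3 proves the instability theorem, and Section 4 proves the decay estimates. Section 5 lists what remains open.

## 2. The model and some preliminaries

### 2.1. The flow with thermal noise

Write $Q=\sqrt{|a|/(2c)}\begin{pmatrix}u_1&u_2\\u_2&-u_1\end{pmatrix}$ and $u=u_1+iu_2$. Measure time in units of $1/|a|$ and length in units of $\sqrt{L/|a|}$. With noise added, (1.1) becomes
$$du=\big(\Delta u+F(u)\big)dt+\sigma(t)(1-\Delta)^{-2}dW,\qquad F(u)=(1-|u|^2)u, \tag{2.1}$$
on $\mathbb T=(\mathbb R/\Lambda\mathbb Z)^2$, $\Lambda\in\mathbb N$. Here $W$ is a cylindrical Wiener process on $L^2(\mathbb T;\mathbb C)$. The noise is smoothed at the core scale so that zeros make sense. The amplitude is deterministic, with $0<\sigma_-\le\sigma(t)\le\sigma_+\le1$ on $[0,T]$. The initial state is any continuous function.

The **defect density** is
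$$n(t)=\Lambda^{-2}\,\mathbb E\,\#\{\text{unit cells of }\mathbb T\text{ that contain a zero of }u(t)\}.$$

From now on $c,C$ denote positive constants and a dot denotes the scalar product of $\mathbb R^2=\mathbb C$. The second variation of the energy $\mathcal E(u)=\int\frac12|\nabla u|^2+\frac14(1-|u|^2)^2$ is
$$\mathcal B_u(\psi)=\int|\nabla\psi|^2-(1-|u|^2)|\psi|^2+2(u\cdot\psi)^2\,dx .$$

Let $z$ solve $dz=(\Delta-1)z\,dt+\sigma(1-\Delta)^{-2}dW$ with $z(0)=0$. Then $v=u-z$ solves $v_t=\Delta v+F(u)+z$. For $t\ge2$ set
$$\zeta(x,t)=\sup_{t-2\le t'\le t}\|z(t')\|_{C^3(B_3(x))}.$$

**Lemma 2.1.** *With constants independent of $\Lambda$ and of the initial state:*

1. $\mathbb E\zeta^j\le C_j\sigma_+^j$ *for every* $j$;
2. *if $\zeta(x,t)\le1$, then $u(t)$ and $v(t)$ are bounded in $C^3(B_1(x))$ by an absolute constant $K$;*
3. $\mathbb E\int_2^T\!\int_{\mathbb T}|v_t|^2\le C\Lambda^2(1+\sigma_+^2T)$.

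*Proof.* The Fourier coefficient of $z$ at frequency $\xi$ has variance at most $C\sigma_+^2\Lambda^{-2}(1+|\xi|^2)^{-5}$. Hence the derivatives of $z$ up to order three are Hölder continuous in mean square, uniformly in $\Lambda$. Kolmogorov's criterion gives (1).

Next we argue as in [17]. On $B_3(x)\times(t-2,t]$,
$$(\partial_t-\Delta)|v|^2\le-|v|^4+C(1+\zeta)^4 .$$
Compare $|v|^2$ with a large multiple of $(1+\zeta)^2+(t'-t+2)^{-1}+(9-|x'-x|^2)^{-2}$. This gives $|v|\le C(1+\zeta)$ on a smaller cylinder. Interior parabolic estimates then give $|\nabla v|\le C(1+\zeta)^3$ and (2).

In particular $\mathbb E\,\mathcal E(v(2))\le C\Lambda^2$, and $\mathbb E|F(u)-F(v)+z|^2\le C\sigma_+^2$ for $t\ge2$. Now (3) follows from
$$\tfrac{d}{dt}\mathcal E(v)\le-\tfrac12\|v_t\|_{L^2}^2+\tfrac12\|F(u)-F(v)+z\|_{L^2}^2 .\qquad\square$$

### 2.2. The radial defect

Let $U=f(r)e^{i\theta}$ be the degree-one solution of $\Delta U+F(U)=0$. We use the following known facts; see [8] and [5, Section 2]. The function $f$ is smooth and odd. It satisfies $0<rf'<f<1$ for $r>0$, and $f=f'(0)r(1-r^2/8+O(r^4))$ at $0$. At infinity, $r^2(1-f^2)\to1$ and $r^3f'\to1$.

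Put $s=\log r$ and
$$y=f^2,\quad \mu=r^2y,\quad k=\frac{rf'}f,\quad \kappa=1-k,\quad \ell=\frac\kappa{r^2},\quad q=-\frac{k'}r,\quad \xi=\frac q\ell,\quad M=\frac k\ell,\quad N=\frac k{1-y}.$$
The equation for $f$ gives $1-y=\ell(1+k+\xi)$, hence $M=N(1+k+\xi)$, and
$$y_s=2ky,\quad k_s=-\kappa\xi,\quad \ell_s=\ell(\xi-2),\quad M_s=M\Big(2-\frac\xi k\Big),\quad \xi_s=2(1+k)^2+2\xi-\xi^2-2M. \tag{2.2}$$
As $s\to-\infty$, $(k,\ell,\xi,M)\to(1,\frac14,2,4)$. As $s\to\infty$, $k,\ell\to0$ and $M,N\to1$.

**Lemma 2.2.** *For all $r>0$,*
$$2k\le\xi\le8\ell\le\tfrac23(1+2k),\qquad 1\le M\le4,\qquad 1\le N\le\bar N:=\tfrac15(8-3k).$$

*Proof. Step 1.* Let $V=M/(1+6k-3k^2)$, which tends to $1$ at both ends. Where $\xi=2k$, the derivative $(\xi-2k)_s$ has the sign of $1-V$. Also
$$(\log V)_s=2-\xi\Big(\frac1k-\frac{6\kappa^2}{1+6k-3k^2}\Big),$$
and the bracket lies in $(0,1/k)$. So $V$ strictly increases wherever $\xi\le2k$. On a maximal interval where $\xi<2k$, we would have $V\ge1$ at the left end and $V\le1$ at the right end. This is impossible, so $\xi\ge2k$.

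It follows that $k$, $M$ and $y/\kappa$ are nonincreasing in $s$. Thus $1\le M\le4$ and $y\ge\kappa$; the latter was also proved in [5]. Equivalently $N\ge1$, so $\ell\le k/(1+k+\xi)<\frac14$.

*Step 2.* Let $\Psi=(1-4\ell)/\kappa\in(0,1]$ and $g=8\ell-\xi$. Then $\Psi(+\infty)=1$, $g(-\infty)=0$, and
$$\Psi_s=\frac g\kappa,\qquad g_s=\frac{\kappa^2}{4\ell}\Theta-g(16\ell+\xi-2),\qquad \Theta=16\Psi^2-8\Psi-2-2\kappa\Psi(4\Psi^2-1).$$
The function $\Theta$ is negative for $\Psi\le\frac12$. For $\frac12<\Psi\le1$ it increases with $\Psi$ and decreases with $\kappa$.

Suppose that $g<0$ on a maximal interval. Then $\Psi$ decreases there, so the right end is finite, and $\Theta\ge0$ at that end. Hence $\Theta>0$ at all earlier points of the closure of the interval. At a finite left end this gives $g_s>0$, a contradiction. If the left end is $-\infty$, then $g_s>0$ near $-\infty$, which contradicts $g(-\infty)=0$.

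Therefore $g\ge0$ and $\Psi$ is nondecreasing. If $\Psi(-\infty)<\frac23$, then $\Theta<0$ and $g_s<0$ near $-\inf$, which is again impossible. So $\Psi\ge\frac23$, that is, $8\ell\le\frac23(1+2k)$.

*Step 3.* Now let $V=(N-k)/\kappa$. We must show $V\le\frac85$. We have $V(+\infty)=1$ and $(\log V)_s=2N-\xi/k$. Put $\bar\xi=2k\bar N$. Where $V\ge\frac85$, (2.2) gives
$$(\xi-\bar\xi)_s\le-\tfrac6{25}\kappa(5-30k+68k^2-18k^3)+(\xi-\bar\xi)(2-\xi-\bar\xi-2\bar N+\kappa\bar\xi_k). \tag{2.3}$$
The cubic is at least $5-30k+50k^2>0$, and the last bracket tends to $-4$ at $-\infty$.

If $V>\frac85$ somewhere, there is a maximal interval on which both $V>\frac85$ and $\xi>\bar\xi$. Consider its left end. By (2.3), it is neither $-\infty$ nor a point where $\xi=\bar\xi$. So $V=\frac85$ and $\xi>\bar\xi$ there. Then $V_s<0$, a contradiction. $\square$

We may therefore use $k\in(0,1)$ as a coordinate. Define the measure
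$$d\nu=yq\,ds=yr^{-2}|dk| .$$
By Lemma 2.2, $2\ell^2\le q\le8\ell^2$. Hence $yq$ is comparable to $r^{-4}$ for $r\ge1$, and $\int(1+r^2)\,d\nu<\infty$.

### 2.3. Two inequalities for the weights

Let
$$\mathcal Mg=-\frac1{2y}(yg_s)_s+\mu g .$$
A bounded $g$ with $\mathcal Mg\le0$ on $\mathbb R$ is nonpositive. The same holds on $(-\infty,s_1]$ if $g(s_1)\le0$. Indeed, on a component of $\{g>0\}$ the function $yg_s$ would be increasing, and nonnegative at the left end.

For large $C_0$, the bounded function $g_0=C_0+e^{-r}$ satisfies $\mathcal Mg_0\ge c(r+r^2)$. So if $|A|\le C(r+r^2)$, the equation $\mathcal Mg=A$ has a unique bounded solution $\mathcal GA$. The operator $\mathcal G$ preserves order. By Green's identity it is symmetric with respect to $y\,ds$ when one of the two arguments vanishes for large $r$.

With $\rho=\kappa(\xi-1)^2+\xi-1-k$, define
$$A_1=2yk^2-2\ell\rho,\qquad A_2=\kappa\ell\big(1+(\xi-1)^2\big),\qquad \omega=\frac{2yk^2+2\ell\rho}q,\qquad \upsilon=\kappa(2-\xi)\ge0 .$$
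For $m\in[0,1]$ and $\bar k=\min\{k,\frac12\}$, set
$$\gamma_0=\Big(\frac{59+9\bar k}{80}-\frac1{10\bar k}\Big)_+,\qquad\gamma_m=m+(1-m)\gamma_0,$$
$$\Gamma=\min\{\tfrac83,\Gamma_*\},\qquad\Gamma_*=\begin{cases}\frac{160}9k\kappa(1+k\kappa),&k\le\frac12,\\[2pt] \frac{80}9\sqrt{2k}\,\kappa,&k>\frac12.\end{cases}$$
Each $\gamma_m$ is nondecreasing in $k$ and constant for $k\ge\frac12$.

**Lemma 2.3.** *We have $A_1,A_2\ge0$ and $\mathcal G(A_1+mA_2)\ge\gamma_mq$.*

*Proof.* From (2.2) we get $q_s=2[(1+k)\ell-k(y+q)]$, and then
$$\mathcal Mq=2yk^2+\ell(2+2k-2k\xi-\kappa\xi^2)=A_1+A_2,\qquad \mathcal Mk=r^2(1-y).$$
Lemma 2.2 places $\xi$ in $[2k,1+k]$. By convexity, $\rho\le\kappa k^2$ on this interval. Since $\ell\kappa\le y$, it follows that $A_1\ge0$.

Next we show $A_2\le\frac18\mathcal Mk$. Since $\ell\le k/(1+k+\xi)$, it suffices to prove
$$8k\big(1+(\xi-1)^2\big)-(1+k+\xi)^2\le0 .$$
The left side is convex in $\xi$ if $k\ge\frac18$, and decreasing otherwise. At $\xi=2k$ it equals $-\kappa(32k^2-9k+1)<0$. At $\xi=1+k$ it equals $-4\kappa(2k^2+k+1)<0$.

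Therefore $\mathcal GA_1\ge(q-k/8)_+$. Moreover
$$1-\frac k{8q}=1-\frac M{8\xi}\ge1-\frac{\bar N(1+3k)}{16k}=\frac{59+9k}{80}-\frac1{10k}.$$
So $\mathcal GA_1\ge\gamma_0q$, and $\mathcal G(A_1+mA_2)=mq+(1-m)\mathcal GA_1\ge\gamma_mq$. $\square$

**Lemma 2.4.** *For $m\in[0,1]$ we have $\omega+\min\{2m,1\}\upsilon\le\Gamma\gamma_m$.*

*Proof.* Both sides are affine in $m\in[0,\frac12]$, and only the right side grows for larger $m$. So it suffices to show
$$\omega\le\Gamma\gamma_0,\qquad \omega+\upsilon\le\tfrac12\Gamma(1+\gamma_0). \tag{2.4}$$
Using $yk/\ell=M-k(1+k+\xi)$ and $M\le\bar N(1+k+\xi)$, we find
$$\omega=\frac{2k}\xi(M-2-k-k^2)+2\kappa\xi-2\kappa^2\le\omega_*:=\frac{36k-16k^2-10}5+2\kappa\xi-\frac{4k(1+4k^2)}{5\xi}.$$
Both $\omega_*$ and $\omega_*+\upsilon$ increase with $\xi$, so we may replace $\xi$ by an upper bound.

For $k\ge\frac15$ take $\xi=\frac23(1+2k)$. Then $\upsilon=\frac43\kappa^2$ and $\omega_*=\kappa J$, with the convex function
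$$J=\frac{124k-22}{15}+\frac4{5(1+2k)} .$$

*The range $\frac12\le k<1$.* Here $\gamma_0=\frac{19}{32}$ and $J\le8k-\frac{14}{15}\le\frac{106}{15}k$. So $\omega_*\le8(\frac{53}{120})^2<\frac83\gamma_0$ and $\omega_*\le\Gamma_*\gamma_0$. The second inequality in (2.4) follows because $\frac43\kappa^2\le\frac{13}{64}\Gamma$.

*The range $\frac15\le k\le\frac12$.* Here $\Gamma=\frac83$ and $J\le7.7(k-0.1)$. Thus
$$30k\big(\tfrac83\gamma_0-\omega_*\big)\ge231k^3-245.1k^2+82.1k-8 .$$
This cubic exceeds $0.3$ at $k=\frac15$ and at its local minimum $k=0.435\ldots$, so it is positive on the range. The second inequality in (2.4) then follows from
$$80k(1-\gamma_0-\kappa^2)=8-59k+151k^2-80k^3\ge8-59k+111k^2>0 .$$

*The range $k\le\frac15$.* Lemma 2.2 gives $\xi(1+k+\xi)\le8(1-y)\le8k$, so $\xi\le8k/(1+5k)$. With this value,
$$\omega_*=-2.1+6.7k-3.6k^2-2k^3+\frac{16k\kappa}{1+5k},\qquad \omega_*+\upsilon=-0.1+4.7k-3.6k^2-2k^3+\frac{8k\kappa}{1+5k}.$$
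The tangent bound $k\kappa/(1+5k)\le0.06+0.1k$ gives $\omega_*\le8(k-0.14)$ and $\omega_*+\upsilon\le1.32<\frac43$. On $[0.14,0.2]$ we have $\gamma_0\ge3.5(k-0.14)$ and $\Gamma\ge2.39$. This proves the first inequality in (2.4).

Finally, the tangent bound $8k/(1+5k)\le0.064+5.12k$ gives
$$\omega_*+\upsilon\le-0.036+9.756k-8.72k^2\le8.88k-3.2k^2\le\tfrac12\Gamma_* .$$
The middle step holds because $5.52k^2-0.876k+0.036$ has negative discriminant. $\square$

## 3. Instability of nearly stationary states with defects

Throughout this section $R$ is large and $u\in C^2(B_{2R};\mathbb C)$ satisfies
$$u(0)=0,\qquad\|u\|_{C^2(B_{2R})}\le K,\qquad|\Delta u+F(u)|\le R^{-3}. \tag{3.1}$$
Constants may depend on $K$. Radial integrals run over $r\le R$ unless stated otherwise. We write $\eta=(1+r^2)R^{-2}$, so that $\int\eta\,d\nu\le CR^{-2}$.

### 3.1. A Schwarz lemma for circular means

Let $w=u/f$ and $h=|w|^2-1$. Denote by $\langle\cdot\rangle$ the average over $\theta$, by $\|\cdot\|$ the associated $L^2$ norm, and by $w_n$ the Fourier coefficients of $w$. Define
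$$H=-\langle h\rangle,\qquad X=\|w_s\|^2,\qquad Y=\sum_n(n^2-1)|w_n|^2,\qquad Z=\|h\|^2,$$
$$D(s)=\int_{-\infty}^s\big(4kX+(1+k)\mu Z\big)ds',\qquad S=2X+\tfrac12\mu Z+D .$$
By (3.1), $|w|\le C$ and $|w_s|\le Cr$, so $0\le S\le Cr^2$. Taylor's formula gives $Y\to0$ as $r\to0$.

**Lemma 3.1.** *Let $\tilde H=\mathcal G(S1_{r\le R})$. Then $0\le\tilde H\le C$, and for $r\le R$,*
$$Y=X+D-\tfrac12\mu Z+O(\eta),\qquad H\ge\tilde H-C(R^{-2}+r^4R^{-4}). \tag{3.2}$$
*In particular $\|w\|\le1+O(\eta)$.*

*Proof.* The equation for $w$ is
$$w_{ss}+2kw_s+w_{\theta\theta}+w=\mu hw+O\big(R^{-3}(r+r^2)\big).$$
Multiply by $2w_s$ and average. Up to the error term, $X_s+4kX-Y_s=\frac12\mu Z_s$. Since $\mu_s=2(1+k)\mu$, integration gives the first identity in (3.2), with error $O(R^{-3}(r^2+r^3))$.

Multiplying by $w$ instead, we obtain
$$\mathcal MH=X+Y+\mu Z+O\big(R^{-3}(r+r^2)\big)=S+O\big(R^{-2}(r+r^2)\big).$$
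The barrier $g_0$ gives $\tilde H\le C$. Since $\mathcal M(r^4)\ge-Cr^2$, we can compare $\tilde H-H$ on $r\le R$ with a multiple of $CR^{-2}g_0+r^4R^{-4}$. This gives the inequality in (3.2). $\square$

### 3.2. The test fields

Let $\Pi w=w_1e^{i\theta}+w_{-1}e^{-i\theta}$, and let $p=p(\theta)$ be the value of $\Pi w$ on the circle $k=\frac12$. Put
$$m=\|p\|^2,\qquad E=\|w-p\|^2,\qquad\gamma=\gamma_{\min\{m,1\}} .$$
By Lemma 3.1, $m\le1+O(R^{-2})$.

Let $\chi$ be a smooth cut-off, equal to $1$ on $[0,1]$ and supported in $[0,2)$. With $e_1=1$, $e_2=i$ and $b=r\ell$, define
$$\psi_j=\chi(r/R)\big(f'e_j+iu\,\beta_j\big),\qquad\beta_j=b\,(ip\cdot e_j),\qquad j=1,2 .$$
The functions $f'$ and $\beta_j$ are smooth on the plane. If $u=U$, the bracket equals $\partial_jU$.

**Lemma 3.2.** *We have*
$$\frac1{2\pi}\sum_j\mathcal B_u(\psi_j)\le\int\gamma(\Gamma E-S)\,d\nu+CR^{-2}.$$

*Proof. Step 1: an identity.* Let $\mathcal R=\Delta u+F(u)$, and let $\mathcal B^0$ be $\mathcal B_u$ without its last term. For real compactly supported $g$ and $\beta$, integration by parts gives
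$$\mathcal B^0(iu\beta)=\int|u|^2|\nabla\beta|^2-\beta^2u\cdot\mathcal R,$$
$$\mathcal B^0(ge_j,iu\beta)=\int(e_j\cdot iu)(2\nabla g\cdot\nabla\beta+g\Delta\beta)-g\beta\,e_j\cdot i\mathcal R .$$
The field $iu\beta$ does not enter the last term of $\mathcal B_u$. We also have
$$b'=q-\ell,\qquad b''+b'/r-b/r^2=q',\qquad r^2f''=-f\kappa(\xi+k),$$
and hence $-r^2f(2f''b'+f'q')=yq\omega$.

The annulus $R<r<2R$ contributes $O(R^{-2})$, and $\mathcal R$ contributes $O(R^{-3}\log R)$. So, up to $O(R^{-2})$, the quantity $\frac1{2\pi}\sum_j\mathcal B_u(\psi_j)$ equals
$$\int\Big\{2r^2(f''^2-f'^2)+4y^2k^2(1-H)+\mu\big\langle|w|^2(b'^2|p|^2+\ell^2|p_\theta|^2)\big\rangle-2yq\omega\langle w\cdot p\rangle\Big\}ds .$$
Substitute
$$|p_\theta|^2=2m-|p|^2,\qquad 2\langle w\cdot p\rangle=1-H+m-E,$$
$$r^2(b'^2+\ell^2)=A_2,\qquad \mu(\ell^2-b'^2)=yq\upsilon .$$
The terms not involving $w$ add up to $I_1+mI_2-(1+m)I_3+O(R^{-2})$, where
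$$I_1=\int_{\mathbb R}\big(2r^2(f''^2-f'^2)+4y^2k^2\big)ds,\qquad I_2=\int_{\mathbb R}yA_2\,ds,\qquad I_3=\int_{\mathbb R}\omega\,d\nu .$$
The field $\partial_jU$ solves the equation linearized at $U$. Pairing that equation with each of the two summands of $\partial_jU$, and summing over $j$, gives $I_1=I_3$ and $I_2=I_3$. Therefore
$$\frac1{2\pi}\sum_j\mathcal B_u(\psi_j)=-\int y(A_1+mA_2)H\,ds+\int\Big(\omega E-\upsilon\big\langle h(|p|^2-m)\big\rangle\Big)d\nu+O(R^{-2}). \tag{3.3}$$

*Step 2: the first integral.* The weights $yA_1$ and $yA_2$ are nonnegative and $O(r^{-2})$ at infinity. Lemma 3.1, the symmetry of $\mathcal G$ and Lemma 2.3 give
$$\int y(A_1+mA_2)H\,ds\ge\int\gamma S\,d\nu-CR^{-2}.$$

*Step 3: the second integral.* Let $h_2=\sum_nw_n\bar w_{n-2}$, $\alpha=|p_1\bar p_{-1}|\le m/2$ and $\delta=|h_2-p_1\bar p_{-1}|$. Then
$$-\big\langle h(|p|^2-m)\big\rangle\le2\alpha(\delta-\alpha).$$
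We bound $\delta$ in two ways.

First, expand $|w|^2-|p|^2=2p\cdot(w-p)+|w-p|^2$. Since $\|p\cos(2\theta+\theta_0)\|^2=m/2$ for every $\theta_0$, we get $\delta\le\sqrt{2mE}+E$. Hence $2\alpha(\delta-\alpha)\le2mE$.

Second, put $P=\sum_{|n|\ge2}|w_n|^2$, so that $E=P+|w_0|^2+\|\Pi w-p\|^2$. The Cauchy–Schwarz inequality gives
$$|h_2-w_1\bar w_{-1}|^2\le P\big(\|w\|^2+|w_0|^2\big),\qquad|w_1\bar w_{-1}-p_1\bar p_{-1}|\le\tfrac12\|\Pi w+p\|\,\|\Pi w-p\| .$$
By Lemma 3.1, $\delta^2\le2E+O(\eta)$. Hence $2\alpha(\delta-\alpha)\le\delta^2/2\le E+O(\eta)$.

So the second integrand in (3.3) is at most $(\omega+\min\{2m,1\}\upsilon)E+O(\eta)$. Lemma 2.4 completes the proof. $\square$

### 3.3. Control of the Fourier modes

**Lemma 3.3.** *We have*
$$\int\gamma\Gamma E\,d\nu\le\int\gamma\big(S-\tfrac19D\big)d\nu+CR^{-2}.$$

*Proof. Step 1: the modes $|n|\ge2$.* We have $3P\le Y+|w_0|^2$. Use (3.2), and replace $\Gamma$ by $\frac83$ where $k\ge\frac38$. This yields
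$$\Gamma(P+|w_0|^2)\le S-\tfrac19D-\tfrac{10}9X+O(\eta)+\begin{cases}\frac43\Gamma|w_0|^2,&k<\frac38,\\[2pt]\frac{32}9|w_0|^2-\frac{17}{18}\mu Z,&k\ge\frac38.\end{cases} \tag{3.4}$$
Note that $X\ge\|\partial_s\Pi w\|^2+|\partial_sw_0|^2$.

*Step 2: a Hardy inequality.* Let $G=\gamma y/r^2$, so that $\gamma\,d\nu=G\,|dk|$. Then $G_k\ge2G/\xi$, with equality for $k>\frac12$. Let $\Phi=\Phi(k)$ be nonnegative for $k<\frac12$. For any vector-valued function $g$, Young's inequality gives
$$(\mathcal H\Phi)\,G|g|^2\le\tfrac{10}9G|g_s|^2+(\Phi G|g|^2)_k,\qquad \mathcal H\Phi:=\Phi_k+\frac{2\Phi}\xi-\frac{9\Phi^2}{10\kappa^2\xi^2}. \tag{3.5}$$

For $k<\frac12$ take $\Phi_A=Ak^2\kappa^2/(\frac12-k)$, and put $\vartheta=\kappa/(\frac12-k)\ge2$. The expression $\mathcal H\Phi_A$ is concave in $1/\xi\in[0,\frac1{2k}]$. Evaluating it at both ends, we get
$$\mathcal H\Phi_A\ge Ak\kappa\min\Big\{4+\vartheta(\vartheta-2),\ 4+\vartheta+\big(1-\tfrac{9A}{40}\big)\vartheta(\vartheta-2)\Big\}. \tag{3.6}$$
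Here $\vartheta(\vartheta-2)=k\kappa/(\frac12-k)^2\ge4k\kappa$.

*Step 3: the modes $\pm1$.* Take $g=\Pi w-p$, which vanishes at $k=\frac12$. For $k<\frac12$, (3.6) with $A=\frac{40}9$ gives $\mathcal H\Phi_A\ge\Gamma_*$. For $k>\frac12$ take $\Phi=-\frac{40}9k\kappa^2/\log(2k)$. Then $\xi\ge2k$ gives
$$\mathcal H\Phi\ge\frac{80}9\,\frac{\kappa(2k-1)}{\log(2k)}\ge\Gamma_* .$$
Integrate (3.5). The boundary terms at $k=\frac12$ and $k=1$ vanish, and the one at $r=R$ has the favourable sign. Hence
$$\int\gamma\Gamma\|\Pi w-p\|^2d\nu\le\tfrac{10}9\int\gamma\|\partial_s\Pi w\|^2d\nu. \tag{3.7}$$

*Step 4: the mode $0$ for $k\le\frac38$.* Take $A=6$. The second entry in (3.6) is at least $5.2$ for $k\le\frac13$, and at least $3.75$ for $\frac13\le k\le\frac38$. It follows that $\mathcal H\Phi_6\ge\frac43\Gamma$ for $k\le\frac38$. Since $\Phi_6(\frac38)=\frac{675}{256}$,
$$\int_{k\le3/8}\tfrac43\gamma\Gamma|w_0|^2d\nu\le\tfrac{10}9\int\gamma|\partial_sw_0|^2d\nu+\tfrac{675}{256}\,G|w_0|^2\Big|_{k=3/8}. \tag{3.8}$$

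*Step 5: the mode $0$ for $k\ge\frac38$.* At $k=\frac38$, Lemma 2.2 gives $M\le\frac{11}8(\frac{11}8+\frac3M)$, so $M\le\frac{16}5$. Thus $r^2=\kappa M/k\le\frac{16}3$ there, and hence throughout this region.

The mean $\bar u=fw_0$ is $O(r^2)$, because $u(0)=0$. It solves
$$\bar u_{ss}+r^2(1-y)\bar u=r^2f^3\langle hw\rangle+O(r^2R^{-3}),\qquad|\langle hw\rangle|\le\sqrt Z+O(R^{-2}).$$
The first zero of the Bessel function $J_0$ exceeds $\sqrt{16/3}$. By Sturm comparison, the Cauchy kernel of the left side is positive in this region. It is then concave in $s$, and so at most $s-s'$.

Put $\mathcal Z=\int_{k\ge3/8}\gamma\mu Z\,d\nu$. The Cauchy–Schwarz inequality gives
$$|\bar u(s)|^2\le\mathcal Z\int_{-\infty}^s(s-s')^2\Big(\frac{r^4y}{\gamma\kappa\xi}\Big)(s')\,ds'+O(r^4R^{-2}).$$
From $N\le\bar N$ and $\xi\ge2k$ we have $y/(\kappa\xi)\le4/(k(8-3k))$. This bound and $1/\gamma$ are both nondecreasing in $s$. Since $\int_{-\infty}^s(s-s')^2e^{4s'}ds'=r^4/32$,
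$$G|w_0|^2\le\frac{r^2}{8k(8-3k)}\,\mathcal Z+O(R^{-2}). \tag{3.9}$$
The coefficient of $\mathcal Z$ is at most $\frac{128}{495}$ at $k=\frac38$, and at most $\kappa/(10k^2)$ throughout. So, up to $O(R^{-2})$,
$$\tfrac{675}{256}G|w_0|^2\Big|_{k=3/8}+\tfrac{32}9\int_{k\ge3/8}\gamma|w_0|^2d\nu\le\Big[\tfrac{675}{256}\cdot\tfrac{128}{495}+\tfrac{32}{90}\big(\tfrac53-\log\tfrac83\big)\Big]\mathcal Z .$$
The bracket is less than $0.93<\frac{17}{18}$. Combining this with (3.4), (3.7) and (3.8) proves the lemma. $\square$

**Theorem 3.4.** *For every $K$ there are $c,C>0$ with the following property. Let $d\ge2$ and $R=Cd^2$. Suppose that $u$ satisfies (3.1) and has a second zero $x_1$ with $1\le|x_1|\le d$. Then there is $\psi\in C_c^2(B_{2R})$ such that*
$$\|\psi\|_{L^2}=1,\qquad\|\psi\|_{H^2}\le d^{\,C},\qquad\mathcal B_u(\psi)\le-\frac{c}{d^4\log d}.$$

*Proof.* Lemmas 3.2 and 3.3 give
$$\frac1{2\pi}\sum_j\mathcal B_u(\psi_j)\le-\frac19\int\gamma D\,d\nu+CR^{-2}. \tag{3.10}$$
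We claim that $\int\gamma D\,d\nu\ge cd^{-4}$.

Suppose first that $m\ge\frac12$, so that $\gamma\ge\frac12$. We have $|w|\le\frac12$ on a disc of fixed radius about $x_1$. Since $\int\mu Z\,ds=\frac1{2\pi}\int yh^2dx$, it follows that $D\ge c$ for $r\ge d+1$. The claim follows from $yq\ge cr^{-4}$.

Suppose next that $m<\frac12$, and let $\delta$ be the value of $D$ at $k=\frac38$. There is a circle with $\frac38\le k\le\frac12$ on which $X+Z\le C\delta$. On that circle, (3.2) and (3.9) give $P+|w_0|^2\le C\delta+O(R^{-2})$. Also $\|w\|^2\ge1-\sqrt Z$ and $\|\Pi w-p\|^2\le C\delta$ there. If $\delta$ were small and $R$ large, $m$ would be close to $1$. Hence $\delta\ge c$. Since $\gamma_0>0$ for $\frac14\le k\le\frac38$, the claim follows again.

Take $R=Cd^2$ with $C$ large. By (3.10), $\mathcal B_u(\psi_j)\le-cd^{-4}$ for some $j$. Then $cd^{-4}\le\|\psi_j\|_{L^2}^2\le C\log R$ and $\|\psi_j\|_{H^2}\le CR$. Normalizing $\psi_j$ finishes the proof. $\square$

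**Remark 3.5.** Every equilibrium on $\mathbb T$ satisfies $|u|\le1$ and a universal $C^2$ bound. Taking $d=c\sqrt\Lambda$ shows that an equilibrium with $\mathcal B_u\ge0$ has defect density $O(1/\Lambda)$. So even without noise there is no stable state with a macroscopic density of defects.

## 4. Decay estimates

We return to (2.1), with $K$ from Lemma 2.1. Given $d\ge2$, take $R$ and $c$ from Theorem 3.4 and set
$$\lambda=\frac{c}{2d^4\log d},\qquad\tau=\frac{C_1}\lambda\log\frac d{\sigma_-}.$$
Below, $C_1$ is a large and $c_1$ a small absolute constant. In particular $3R+1\le\tau$.

Assume $\Lambda\ge20\tau$. Fix $x_0\in\mathbb T$ and $t_0\in[2,T-\tau]$, and centre all balls at $x_0$. Consider three events:

- $\mathsf A$: $u(t_0)$ has two zeros in $B_{d/2}$ at distance at least $1$;
- $\mathsf B$: $\|u(t_0)\|_{C^2(B_{5\tau})}\le K$, and $|\Delta u+F(u)|\le R^{-3}$ on $B_{3R}$ at time $t_0$;
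- $\mathsf C$: $|u(t)-u(t_0)|\le c_1/\tau$ on $B_{5\tau}\times[t_0,t_0+\tau]$.

We first show that an unstable state is unlikely to stay at rest.

**Lemma 4.1.** *On $\mathsf A\cap\mathsf B$ we have $\mathbb P(\mathsf C\mid u(t_0))\le\frac34$.*

*Proof.* By the Markov property we may regard $u(t_0)$ as fixed. Apply Theorem 3.4 at one of the two zeros, and mollify at a scale $d^{-C}$. We obtain $\psi$ supported in $B_{3R}$ with
$$\|\psi\|_{L^2}=1,\qquad\|(1-\Delta)^2\psi\|_{L^2}\le d^{\,C},\qquad\mathcal B_{u(t_0)}(\psi)\le-\lambda .$$

*Step 1: a coupling.* Let $t_*=d^{-C_2}$ with $C_2$ large, and let $\alpha=\sigma_-\sqrt{t_*}/\|(1-\Delta)^2\psi\|_{L^2}$. Let $\tilde u$ start from $u(t_0)$, with the same noise and with the extra force $\alpha\psi/t_*$ during $[t_0,t_0+t_*]$. Let $\tilde{\mathsf C}$ be the event $\mathsf C$ for $\tilde u$.

By the Cameron–Martin formula, the relative entropy of the two laws is at most $\frac12$. Pinsker's inequality gives $\mathbb P(\tilde{\mathsf C})\ge\mathbb P(\mathsf C)-\frac12$. It therefore suffices to show that $\mathsf C$ and $\tilde{\mathsf C}$ cannot both occur. Suppose that they do.

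*Step 2: localization.* The difference $g=\tilde u-u$ solves
$$g_t=\Delta g-\mathcal Vg+\frac\alpha{t_*}\psi\,1_{t\le t_0+t_*},\qquad\mathcal V=-\int_0^1F'(u+\vartheta g)\,d\vartheta\ge-1 .$$
The energy estimate with the weight $\Omega=\exp\operatorname{dist}(\cdot,B_{3R})$ gives
$$\|\Omega g(t)\|_{L^2}\le\alpha e^{2(t-t_0)},\qquad\int_{t_0}^{t_0+\tau}\|\Omega g\|_{H^1}^2\,dt\le C\alpha^2e^{4\tau}.$$

Let $\varphi$ be $g$ multiplied by a cut-off between $B_{5\tau-1}$ and $B_{5\tau}$. On that annulus $\Omega\ge e^{4\tau}$. Let $\mathcal L=-\Delta-F'(u(t_0))$, with Dirichlet conditions on $B_{5\tau}$. On $\mathsf C\cap\tilde{\mathsf C}$,
$$\varphi_t=-\mathcal L\varphi+\frac\alpha{t_*}\psi\,1_{t\le t_0+t_*}+\mathsf f, \tag{4.1}$$
where
$$\|\mathsf f\|_{L^2}\le\frac{Cc_1}\tau\|\varphi\|_{L^2}+\mathsf e(t),\qquad\int\mathsf e^2dt\le C\alpha^2e^{-4\tau}.$$

*Step 3: growth.* At $t_1=t_0+t_*$, Duhamel's formula gives
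$$\|\varphi(t_1)/\alpha-\psi\|_{H^1}\le C\big(d^{\,C}\sqrt{t_*}+e^{-2\tau}\big).$$
Let $\mathcal N=(\mathcal L\varphi,\varphi)/\|\varphi\|_{L^2}^2$. If $C_2$ and $C_1$ are large, then $\|\varphi(t_1)\|_{L^2}\ge\alpha/2$ and $\mathcal N(t_1)\le-\lambda/2$.

For $t>t_1$, the Dirichlet quotient computation of [1] applied to (4.1) yields
$$\mathcal N'=\frac{-2\|(\mathcal L-\mathcal N)\varphi\|_{L^2}^2+2((\mathcal L-\mathcal N)\varphi,\mathsf f)}{\|\varphi\|_{L^2}^2}\le\frac{\|\mathsf f\|_{L^2}^2}{2\|\varphi\|_{L^2}^2},$$
$$(\log\|\varphi\|_{L^2})'\ge-\mathcal N-\frac{\|\mathsf f\|_{L^2}}{\|\varphi\|_{L^2}} .$$
As long as $\|\varphi\|_{L^2}\ge\alpha/4$, the bound on $\mathsf f$ shows that $\mathcal N$ increases by at most $C/\tau\le\lambda/4$. It also shows that $\int\|\mathsf f\|_{L^2}/\|\varphi\|_{L^2}\,dt\le\frac12$. By continuity,
$$\|\varphi(t)\|_{L^2}\ge\tfrac12e^{-1/2}\alpha\,e^{\lambda(t-t_1)/4}\qquad\text{for }t_1\le t\le t_0+\tau .$$
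Since $\alpha\ge\sigma_-d^{-C}$, the right side at $t_0+\tau$ is as large as we like when $C_1$ is large. But on $\mathsf C\cap\tilde{\mathsf C}$ we have $\|\varphi\|_{L^2}\le(2c_1/\tau)|B_{5\tau}|^{1/2}\le C$. This is a contradiction. $\square$

**Theorem 4.2.** *There is an absolute constant $C$ such that, for every initial state, every $T\ge1$ and every $\Lambda\ge T^{1/8}$, the solution of (2.1) satisfies*
$$\frac1T\int_0^Tn(t)\,dt\le C\Big[\Big(\frac1T+\sigma_+^2\Big)\log^8\frac e{\sigma_-}\Big]^{1/18}.$$

*Proof.* Put $\varepsilon=T^{-1}+\sigma_+^2$ and $d=[\varepsilon\log^8(e/\sigma_-)]^{-1/36}$. We must bound the left side by $Cd^{-2}$. Since $n\le1$, we may assume that $d$ is large. Then
$$\tau^8\varepsilon\le Cd^{-4}\log^{16}d\le d^{-2}. \tag{4.2}$$
In particular $20\tau\le T^{1/8}\le\Lambda$. Let $\bar{\mathbb P}$ denote probability averaged over $x_0\in\mathbb T$ and $t_0\in[2,T-\tau]$. Lemma 4.1 gives
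$$\bar{\mathbb P}(\mathsf A)\le\bar{\mathbb P}(\mathsf B^c)+4\bar{\mathbb P}(\mathsf C^c).$$

Let $\mathsf Z$ be the event that $\zeta\le\min\{c_1/(4\tau),R^{-3}/6\}$ on $B_{6\tau}\times[t_0,t_0+\tau]$. Cover this set by $O(\tau^3)$ unit cylinders. Since $R^2\le C\tau$, Lemma 2.1(1) gives $\mathbb P(\mathsf Z^c)\le C\tau^6\sigma_+^2$.

On $\mathsf Z$, Lemma 2.1(2) gives the $C^2$ bound required in $\mathsf B$. It also shows that $v$ and $v_t$ are bounded and uniformly Lipschitz in space. A function $g$ with such bounds satisfies $\int_{B_1(x)}|g|^2\ge c|g(x)|^4$. Since $\Delta u+F(u)=v_t+\Delta z-z$, on $\mathsf Z$ we have
$$\mathsf B^c\ \Longrightarrow\ \int_{B_{4R}}|v_t(t_0)|^2\ge cR^{-12},\qquad\quad \mathsf C^c\ \Longrightarrow\ \int_{t_0}^{t_0+\tau}\!\!\int_{B_{6\tau}}|v_t|^2\ge c\tau^{-5}.$$
By Lemma 2.1(3), these two integrals have averaged expectations at most $CR^2\varepsilon$ and $C\tau^3\varepsilon$. Markov's inequality and (4.2) now give
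$$\bar{\mathbb P}(\mathsf A)\le C(\tau^6+R^{14}+\tau^8)\varepsilon\le Cd^{-2}.$$

Finally, let $\mathcal D$ be a maximal $1$-separated set of zeros of $u(t_0)$. At most $C\#\mathcal D$ unit cells contain a zero. The ball $B_{d/2}(x_0)$ contains at most one point of $\mathcal D$ if $\mathsf A$ fails, and at most $Cd^2$ points in any case. Integrating over $x_0$,
$$\#\mathcal D\le C\int_{\mathbb T}(d^{-2}+1_{\mathsf A})\,dx_0 .$$
Take expectations and average over $t_0$. The omitted times form a fraction $(\tau+2)/T\le Cd^{-2}$ of $[0,T]$. This proves the theorem. $\square$

At constant amplitude $\sigma$, the averaged density therefore falls to $O(\delta)$ within time $\delta^{-18}\log^8(e/\sigma)$, provided that $\sigma^2\log^8(e/\sigma)\le\delta^{18}$. If the noise is switched off gradually, the bound tends to zero.

**Corollary 4.3.** *Let $T\ge3$ and $\Lambda\ge T^{1/8}$. For every initial state,*
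$$\frac1T\int_T^{2T}n(t)\,dt\le C_\beta\begin{cases}\big(T^{-1}\log^8(T/\sigma_0)\big)^{1/18}&\text{if }\sigma(t)=\sigma_0(1+t)^{-\beta},\ \beta\ge\frac12,\ 0<\sigma_0\le1,\\[3pt] T^{-(1-8\beta)/18}&\text{if }\sigma(t)=\exp(-t^\beta),\ 0<\beta<\frac18.\end{cases}$$

*Proof.* Restart the flow at time $T$ and apply Theorem 4.2. $\square$

## 5. Concluding remarks

We have shown that the planar $Q$-tensor flow with small noise cannot freeze at a macroscopic density of defects, and that it sheds defects at an algebraic rate. Three questions remain open.

1. The predicted exponent is $1$, not $1/18$. Reaching it would require following defects over distances comparable to their spacing.
2. We do not treat the noiseless flow with random initial data.
3. Section 3 uses the identification of planar $Q$-tensors with complex numbers, so it does not apply to $3\times3$ tensors or to disclination lines.
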